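\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\Ab}{\mathcal A}
\newcommand{\Step}[2]{\medskip\noindent\textbf{Step #1 -- #2.}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\title[Wave propagators on two-step groups]{Boundedness of wave propagators on two-step Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

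\begin{abstract}
We study the fixed-time $L^p$ regularity of the wave equation for sub-Laplacians on two-step Carnot groups of topological dimension $d$. Martini and M\"uller conjectured that the Euclidean loss of $(d-1)/2$ derivatives in $L^1$ persists whenever the spectral multiplier threshold is $d/2$. We disprove this in every dimension $d\ge6$. In our examples, which include the free group on three generators, the sharp loss is $d|1/p-1/2|$ for all $p$. We also prove upper bounds which give the Euclidean loss on Heisenberg--Reiter groups, on products of M\'etivier groups, and on all groups whose second layer has dimension at most two. For almost every two-step group, the Euclidean loss holds if and only if the second layer has smaller dimension than the first.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the $L^p$ norms of the operators
\[
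W_\lambda=\chi(\sqrt L/\lambda)\,e^{i\sqrt L},\qquad \lambda\ge1,\quad \chi\in C_c^\infty((0,\infty)),
\]
where $L$ is a homogeneous sub-Laplacian on a two-step Carnot group $G$. The layers of $G$ have dimensions $d_1$ and $d_2$. Its topological dimension is $d=d_1+d_2$ and its homogeneous dimension is $Q=d_1+2d_2$. For $1\le p\le\infty$, let $\vs_p$ be the infimum of all $s\ge0$ such that $\|W_\lambda\|_{L^p\to L^p}\le C_{\chi,s}\lambda^s$ for every $\chi$. This is the number of derivatives that the wave equation loses in $L^p$. By dyadic summation, $(1+L)^{-s/2}e^{i\sqrt L}$ is $L^p$-bounded for $s>\vs_p$ and unbounded for $s<\vs_p$.

For the Laplacian on $\R^d$, A. Miyachi \cite{Mi} and J. Peral \cite{Pe} found that
\begin{equation}\label{eq:euclid}
\vs_p=(d-1)\Big|\frac1p-\frac12\Big|,\qquad 1\le p\le\infty .
\end{equation}
A. Seeger, C. Sogge and E. Stein \cite{SSS} extended this to Fourier integral operators, and so to elliptic operators on compact manifolds.

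For sub-Laplacians, the first quantity to be studied was the threshold $\vs_{\rm mult}$ in the Mihlin--H\"ormander theorem. M. Christ \cite{Ch}, and G. Mauceri and S. Meda \cite{MaMe}, proved that $\vs_{\rm mult}\le Q/2$. W. Hebisch \cite{He}, and D. M\"uller and Stein \cite{MS94}, discovered that $\vs_{\rm mult}=d/2$ on Heisenberg groups. A. Martini and M\"uller obtained the same value on the free group $N_{3,2}$ on three generators \cite{MM13}, and on all two-step groups with $d\le7$ or $d_2\le2$ \cite{MM14}. Martini \cite{Ma} obtained it on a class containing the Heisenberg--Reiter groups. See \cite{MM16} for the sharpness of these results and \cite{Ni} for $p$-specific versions.

For the wave equation, \eqref{eq:euclid} was proved on Heisenberg groups by M\"uller and Stein \cite{MS99}, and on groups of Heisenberg type by M\"uller and Seeger \cite{MSe}. Martini, M\"uller and S. Nicolussi Golo \cite{MMN} showed that $\vs_p$ is never smaller than the value in \eqref{eq:euclid}. The closest work to ours is that of Martini and M\"uller \cite{MM24}, who proved \eqref{eq:euclid} on all M\'etivier groups. These are the groups on which $\ad_x=[x,\cdot\,]$ maps the first layer onto the second for every $x\ne0$. In \cite[Section 1.1]{MM24} they put forward the conjecture that
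\begin{equation}\label{eq:conj}
\vs_{\rm mult}=\frac d2\quad\Longrightarrow\quad \vs_1=\frac{d-1}2 ,
\end{equation}
and they left the remaining two-step groups open. We address this problem in three ways.

First, \emph{the conjecture \eqref{eq:conj} is false}. On $N_{3,2}$, where $d=6$ and $\vs_{\rm mult}=3$, we show that
\[
\vs_p=d\,\Big|\frac1p-\frac12\Big|,\qquad 1\le p\le\infty .
\]
The same formula holds on every group of constant rank (Definition \ref{def:inv}) on which no $\ad_x$ is onto; see Theorem \ref{thm:counter}.

Second, \emph{\eqref{eq:euclid} holds far beyond the M\'etivier class}. Theorem \ref{thm:general} bounds $\vs_1$ on an arbitrary two-step group in terms of an explicit integral. Theorem \ref{thm:const} gives a second bound for groups of constant rank. They yield \eqref{eq:euclid}, for every sub-Laplacian, on Heisenberg--Reiter groups, on products of M\'etivier groups, and whenever $d_2\le2$ (Theorem \ref{thm:classes}). In particular, $N_{3,2}$ is the only exception with $d\le6$.

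Third, \emph{we decide the generic case}. By Theorem \ref{thm:nec}, \eqref{eq:euclid} fails on every two-step group on which no $\ad_x$ is onto. Together with the upper bounds, this shows that for almost every bracket, \eqref{eq:euclid} holds if and only if $d_2<d_1$ (Theorem \ref{thm:generic}).

Our starting point is the treatment of Fourier integral operators of rank $\kappa$ by A. Israelsson, T. Mattsson and W. Staubach \cite[Section 4]{IMS}, which develops the second dyadic decomposition of \cite{Fe,SSS}. They cut frequency space only in the $\kappa$ directions where the phase requires it. Each piece receives an influence set and is estimated by H\"older's inequality and an $L^2$ bound. We apply this scheme to the frequency dual to the second layer. The cuts that are needed follow the level sets of the eigenvalues of the bracket, and a rank $\kappa$ again counts the pieces.

In place of a parametrix, we subordinate the wave propagator to Mehler's formula, as in \cite{MSe}; related integral formulas for wave kernels appear in \cite{GHK}. The main new point is that, at a fixed point of $G$, each piece is concentrated near a bounded number of times, regardless of caustics and eigenvalue crossings. We deduce this from o-minimality, whose use for oscillatory integrals we borrow from S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich \cite{BGZZ}. The localisation in the first layer goes back to \cite{He}. The lower bounds use the lowest Landau level, as in \cite{BGX}, and ellipsoids adapted to a Hessian, as in \cite{Tao}.

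Section \ref{sec:prelim} collects the background, and Section \ref{sec:sub} contains the subordination formula. In Section \ref{sec:dec} we construct the influence sets and prove the kernel estimates. The upper bounds are proved in Section \ref{sec:upper} and the lower bounds in Section \ref{sec:lower}. Section \ref{sec:appl} applies them to particular classes of groups.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change at each occurrence, and $\lesssim$, $\sim$ have their usual meaning. A constant $C$ that occurs in an exponent depends only on $d_1$ and $d_2$.

\subsection{Basic definitions related to two-step groups}
We write $G=\R^{d_1}\times\R^{d_2}$, $d_2\ge1$, with the product
\[
(x,u)(x',u')=\big(x+x',\,u+u'+\tfrac12[x,x']\big).
\]
The bracket is bilinear and skew-symmetric, and its values span $\R^{d_2}$. We choose coordinates in which $L=-\sum X_j^2$, where the $X_j$ are the left-invariant fields given by the standard basis of $\R^{d_1}$.

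Define $J_\mu$ by $\langle J_\mu x,x'\rangle=\mu\cdot[x,x']$, and put $A_\mu=iJ_\mu$. This Hermitian matrix has eigenvalues $\pm b_j(\mu)$, where $b_1\ge\dots\ge b_{[d_1/2]}\ge0$, and an extra zero if $d_1$ is odd. The $b_j$ are Lipschitz, semialgebraic and homogeneous of degree one. We normalise the second layer so that $|\mu|^2=\sum b_j(\mu)^2$, and we set $\Lambda(\mu)=\sum b_j(\mu)\ge|\mu|$. Let
\[
Z_x=\{\mu:J_\mu x=0\},\qquad R_x=\{J_\mu x:\mu\in\R^{d_2}\},\qquad \Ab=\{x:Z_x\ne\{0\}\}.
\]
Then $\dim Z_x+\dim R_x=d_2$, and $\Ab$ is the algebraic cone of those $x$ for which $\ad_x$ is not onto. We call $x$ \emph{regular} if $\dim Z_x$ is minimal. The regular points form an open set of full measure, on which $Z_x$ varies smoothly.

\begin{Def}\label{def:inv}
For any $G$, set
\[
I(R)=\int_{|\nu|\le R}\frac{d\nu}{\det(1+J_\nu)},\qquad
\omega(G)=\limsup_{R\to\infty}\frac{\log I(R)}{\log R}.
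\]
We say that $G$ has \emph{constant rank} $2r$ if $\rank J_\mu=2r$ for all $\mu\neq0$. In that case we write $b=(b_1,\dots,b_r)$, define the semialgebraic set
\[
\Sigma=\{(x,b(\mu)):\mu\ne0,\ J_\mu x=0\}\subset\R^{d_1}\times\R^r,
\]
and put $\ell=d_1-\dim\Ab$ and $\kappa=\dim\Sigma-\dim\Ab$.
\end{Def}

We have $\det(1+J_\nu)=\prod(1+b_j(\nu)^2)$. A change of sub-Laplacian alters the $b_j$ by bounded factors, so $\omega(G)\in[0,d_2]$ does not depend on $L$. The fibres of $\Sigma\to\Ab$ are nonempty cones in $\R^r\setminus\{0\}$, so $1\le\kappa\le r$. Also, $\ell=0$ exactly when no $\ad_x$ is onto.

\begin{Lem}\label{lem:alg}
Suppose that $J_\mu x=0$ and $\mu\ne0$.
\begin{enumerate}
\item[$(i)$] If $x$ is regular, then $\ran J_\mu\subset R_x$.
\item[$(ii)$] If $G$ has constant rank, then $R_x\subset\ran J_\mu$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $(i)$, given $y$, choose a smooth curve $\mu(s)\in Z_{x+sy}$ with $\mu(0)=\mu$. Differentiation gives $J_\mu y=-J_{\mu'(0)}x$. For $(ii)$, given $\eta$, choose a smooth curve $x(s)\in\ker J_{\mu+s\eta}$ with $x(0)=x$. Then $J_\eta x=-J_\mu x'(0)$.
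\end{proof}

\subsection{Functional calculus and Mehler's formula}
Let $\mathcal K_{F(L)}$ be the convolution kernel of $F(L)$. Its $L^1$ norm equals $\|F(L)\|_{L^1\to L^1}$. By Hulanicki's theorem \cite{Hu}, the map $F\mapsto\mathcal K_{F(L)}$ is continuous from $\mathcal S([0,\infty))$ to $\mathcal S(G)$. By homogeneity, $\|F(tL)\|_{L^p\to L^p}$ does not depend on $t>0$. Duality gives $\vs_p=\vs_{p'}$, and
\begin{equation}\label{eq:interp}
(d-1)\Big|\frac1p-\frac12\Big|\le\vs_p\le2\vs_1\Big|\frac1p-\frac12\Big| .
\end{equation}
The first inequality is \cite[Theorem 1.1]{MMN}, and the second follows by interpolation with $L^2$. Thus \eqref{eq:euclid} is equivalent to $\vs_1\le(d-1)/2$.

Write $f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}\,du$, and let $p_z=\mathcal K_{e^{-zL}}$ for $\re z>0$. Mehler's formula (see \cite[Section 2]{MM16}) states that
\begin{equation}\label{eq:mehler}
p_z^\mu(x)=(4\pi z)^{-d_1/2}\,a_z(\mu)\,e^{-\Psi_z(x,\mu)},
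\end{equation}
where
\[
a_z(\mu)=\prod_j\frac{zb_j(\mu)}{\sinh zb_j(\mu)},\qquad
\Psi_z(x,\mu)=\tfrac14\langle A_\mu\coth(zA_\mu)x,x\rangle .
\]
Here $\re\Psi_z\ge0$, and $p_{z/\tau}(x,u)=\tau^{Q/2}p_z(\sqrt\tau x,\tau u)$ for $\tau>0$.

Suppose that $\rank J_\mu=2r$ and $F\in C_c^\infty(\R)$. Expand \eqref{eq:mehler} in powers of the $e^{-2zb_j}$, and write $F$ as a superposition of exponentials with $\re z=1$. This gives the Laguerre expansion
\begin{equation}\label{eq:laguerre}
\mathcal K_{F(L)}^\mu(x)=\sum_{n\in\Z_{\ge0}^r}c_n(x,\mu)\int_{\ker J_\mu}F\Big(|\xi|^2+\sum_{j\le r}(2n_j+1)b_j\Big)e^{i\xi\cdot x}\,d\xi ,
\end{equation}
with $c_0(x,\mu)=(2\pi)^{r-d_1}b_1\cdots b_r\exp(-\frac14\langle|A_\mu|x,x\rangle)$. In particular $\mathcal K^\mu_{F(L)}=0$ when $|\mu|>\max\supp F$.

\subsection{Integrals of subanalytic functions}
A function is \emph{globally subanalytic} if it is definable in the structure $\R_{\rm an}$. This class contains the semialgebraic functions and the restrictions of analytic functions to compact boxes, and it is closed under composition. We use three known facts.
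\begin{enumerate}
\item[(a)] If $f(v,\nu)$ is globally subanalytic, then so is the set of $v$ for which $f(v,\cdot)$ is integrable. On that set, $\int f(v,\nu)\,d\nu$ is a polynomial in globally subanalytic functions and their logarithms \cite{CLR}.
\item[(b)] Such polynomials are definable in $\R_{\rm an,exp}$, which is o-minimal \cite{DM}. Hence $C^k$ cell decomposition and uniform finiteness apply to them \cite{vdD}.
\item[(c)] For $\delta\lesssim1$, the $\delta$-neighbourhood of a bounded semialgebraic set of dimension $e$ in $\R^n$ has volume $O(\delta^{n-e})$ \cite[Chapter 5]{YC}.
\end{enumerate}

\begin{Lem}\label{lem:omin}
Let $f(v,\theta,\nu)$ be complex-valued and globally subanalytic, with $\theta\in\R$, and let $N\ge1$. There is a constant $C_{f,N}$ with the following property. If $v$ is such that $\int|f(v,\theta,\nu)|\,d\nu\le B$ for all $\theta$, then there is a nonempty set $\mathcal Z\subset\R$ of at most $C_{f,N}$ points such that
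\[
\Big|\partial_\theta^N\int f(v,\theta,\nu)\,d\nu\Big|\le C_{f,N}\,B\,\dist(\theta,\mathcal Z)^{-N},\qquad\theta\notin\mathcal Z .
\]
\end{Lem}

\begin{proof}
We may assume that $f$ is real. Call the integral $F(\theta)$. By (a) and (b) there is a set $\mathcal Z$, of cardinality bounded independently of $v$, such that on each complementary interval $F$ is $C^{N+1}$ and both $F^{(N)}$ and $F^{(N+1)}$ have constant sign. Let $\delta=\frac12\dist(\theta,\mathcal Z)$. On one of the intervals $[\theta-\delta,\theta]$ and $[\theta,\theta+\delta]$ we have $|F^{(N)}|\ge|F^{(N)}(\theta)|$. The $N$-th difference of $F$ with step $\delta/N$ on that interval gives $|F^{(N)}(\theta)|(\delta/N)^N\le2^NB$.
\end{proof}

\section{Subordination to complex-time heat kernels}\label{sec:sub}

Let $N\ge0$ be an integer, let $0<h\le1/\lambda$, and put $\zeta=h-i$. For $\theta\in\R$ define
\begin{equation}\label{eq:K}
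K_\theta(x,u)=\int_0^\infty e^{i\theta\tau}\Big(\frac\tau\lambda\Big)^Ne^{-\tau/\lambda}\,\tau^{Q/2}p_\zeta(\sqrt\tau x,\tau u)\,\frac{d\tau}{\sqrt\tau}.
\end{equation}
The next lemma shows that $K_\theta$ can replace the wave kernel at time $2\sqrt\theta$.

\begin{Lem}\label{lem:sub}
Let $\lambda$ be large. The following hold uniformly in $h$, and in $\theta$ in a compact subset of $(0,\infty)$.
\begin{enumerate}
\item[$(i)$] $\|W_\lambda\|_{L^1\to L^1}=\|m(\sqrt L/\lambda)K_\theta\|_{L^1}$ for some $m=m_{\lambda,h,\theta}$ in a bounded subset of $C_c^\infty((0,\infty))$.
\item[$(ii)$] $\|K_\theta\|_{L^1}\lesssim\lambda^s$ for every $s>\vs_1$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $y=\lambda^{-1}-i\theta$. Then $K_\theta$ is the kernel of $F(\sqrt L)$, where
\[
F(\sigma)=\int_0^\infty e^{-y\tau-\zeta\sigma^2/\tau}\Big(\frac\tau\lambda\Big)^N\frac{d\tau}{\sqrt\tau}
=\lambda^{-N}(-\partial_y)^N\Big(\sqrt{\pi/y}\;e^{-2\sigma\sqrt y\sqrt\zeta}\Big).
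\]
We have $2\sqrt y\sqrt\zeta=-2i\sqrt\theta+\beta/\lambda$, with $\beta=\theta^{-1/2}+h\lambda\,\theta^{1/2}+O(1/\lambda)$. Hence
\[
F(\sigma)=e^{2i\sqrt\theta\sigma}e^{-\beta\sigma/\lambda}P(\sigma/\lambda),\qquad|\beta|\sim\re\beta\sim1 .
\]
Here $P$ is a polynomial of degree $N$. Its leading coefficient has modulus $\sim1$ and its other coefficients are $O(1/\lambda)$.

For $(i)$, take $m(\rho)=\chi(2\sqrt\theta\rho)e^{\beta\rho}/P(\rho)$ and use homogeneity.

For $(ii)$, decompose $F$ dyadically and apply Hulanicki's theorem. The piece with $\sigma\sim2^j$, $j\ge0$, has norm $O(2^{js}(1+2^j/\lambda)^{-s-1})$. Near the origin, first subtract $F(0)$ times a cutoff equal to one there. The remaining pieces with $j<0$ have norm $O(2^j)$. Summation in $j$ gives the claim.
\end{proof}

\section{Decomposition of the kernel and influence sets}\label{sec:dec}

In this section and the next we fix a small $\eps>0$ and an integer $N$ much larger than $1/\eps$, and we take
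\[
h=\lambda^{-1-2\eps}.
\]
A quantity is \emph{negligible} if it is $O(\lambda^{C-N\eps})$. Sums of $O(\lambda^C)$ negligible terms are negligible. Implicit constants may depend on $\eps$ and $N$.

Let $\phi$ be a bounded function supported in $\{|\nu|\le5/h\}$. Let $p_\zeta[\phi]$ be the function on $G$ whose partial Fourier transform is $\phi(\nu)p_\zeta^\nu(x)$. Define $K[\phi](\theta,x,u)$ by \eqref{eq:K}, with $p_\zeta[\phi]$ in place of $p_\zeta$.

\begin{Def}\label{def:infl}
For $\nu,\eta\in\R^{d_2}$ set $|x|_\nu^2=|x|^2+|J_\nu x|^2$ and
\[
\|\eta\|_\nu^2=\min\big\{\|Y_0\|^2+\|Y_1\|^2+\|Y_2\|^2:\ A_\eta=Y_0+A_\nu Y_1+Y_2A_\nu\big\},
\]
where the $Y_j$ are complex matrices with the Hilbert--Schmidt norm. Let $\|\cdot\|_\nu^*$ be the dual norm and $U_\nu$ its unit ball. The \emph{influence sets} are
\[
B_\nu=\{(x,u):|x|_\nu\le\lambda^{2\eps},\ \|u\|^*_\nu\le\lambda^{4\eps}\},\qquad
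B[\phi]=\bigcup_{\nu\in\supp\phi}B_\nu .
\]
\end{Def}

These norms change by bounded factors when $\nu$ moves a bounded distance. In an orthonormal eigenbasis of $A_\nu$, with eigenvalues $\alpha_i$, one has
\begin{equation}\label{eq:norm}
\|\eta\|_\nu^2=\sum_{i,j}\frac{|(A_\eta)_{ij}|^2}{1+\alpha_i^2+\alpha_j^2}.
\end{equation}
Hence $(1+|\nu|)^{-1}|\eta|\lesssim\|\eta\|_\nu\lesssim|\eta|$. Moreover,
\begin{equation}\label{eq:Bvol}
|B[\phi]|\lesssim\lambda^{C\eps},\qquad |B_\nu|\lesssim\lambda^{C\eps}\frac{|U_\nu|}{\det(1+J_\nu)} .
\end{equation}

\begin{Lem}\label{lem:vol}
For $R\ge2$ one has $\int_{|\nu|\le R}|U_\nu|\,d\nu\lesssim(\log R)^{d_2}$.
\end{Lem}

\begin{proof}
Let $F_T(\nu)=T(A_\nu+iT)^{-1}$. Let $F$ be the vector of the real and imaginary parts of the entries of all $F_T$, with $T$ dyadic and $1\le T\le4R$. In an eigenbasis of $A_\nu$,
\[
|(\partial_\eta F_T)_{jk}|=\frac{T\,|(A_\eta)_{jk}|}{|\alpha_j+iT|\,|\alpha_k+iT|}.
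\]
Choosing $T^2\sim1+\alpha_j^2+\alpha_k^2$ for each entry and using \eqref{eq:norm}, we get $|\partial_\eta F(\nu)|\gtrsim\|\eta\|_\nu$. Therefore $|U_\nu|\lesssim\det(dF^{\top}dF)^{1/2}$.

By the Cauchy--Binet formula, this is at most the sum of the moduli of the $O((\log R)^{d_2})$ maximal minors of $dF$. Each minor is the Jacobian of a rational map of bounded degree from $\R^{d_2}$ to $[-1,1]^{d_2}$. By B\'ezout's theorem, every point has $O(1)$ nondegenerate preimages under such a map. The area formula then bounds the integral of the modulus of each minor by a constant.
\end{proof}

\begin{Lem}\label{lem:der}
Let $|\nu|\le5/h$ and $\|\eta\|_\nu\le1$. Then, for $j\ge0$,
\[
|(\eta\cdot\nabla_\nu)^jp_\zeta^\nu(x)|\lesssim_jh^{-j-d_1/2}e^{-ch|x|_\nu^2},\qquad
\int|p_\zeta^\nu(x)|^2\,dx\lesssim h^{-d_1/2}.
\]
\end{Lem}

\begin{proof}
Consider the entire function
\[
S(\alpha)=\int_0^1e^{-2\zeta s\alpha}\,ds=e^{-\zeta\alpha}\frac{\sinh\zeta\alpha}{\zeta\alpha}.
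\]
We have $1/S(\alpha)=\zeta\alpha(\coth\zeta\alpha+1)$ and $x^\top A_\nu x=0$. With $S_0=S(A_\nu)$, it follows that
\begin{equation}\label{eq:S}
a_\zeta(\nu)^{-2}=\det S_0,\qquad \Psi_\zeta(x,\nu)=\frac1{4\zeta}\,x^\top S_0^{-1}x .
\end{equation}

\Step{1}{Real frequencies}
For real $\alpha$ with $h|\alpha|\lesssim1$ we have
\[
h\lesssim|S(\alpha)|\sim|S(-\alpha)|\lesssim(1+|\alpha|)^{-1}
\]
and
\[
\re(\alpha\coth\zeta\alpha)=\frac{\alpha\sinh2h\alpha}{2|\sinh\zeta\alpha|^2}\gtrsim\frac h{|S(\alpha)|^2}.
\]
Consequently
\begin{equation}\label{eq:real}
\|S_0^{-1}\|\lesssim h^{-1},\qquad \re\Psi_\zeta(x,\nu)\gtrsim h|S_0^{-1}x|^2\gtrsim h|x|_\nu^2 .
\end{equation}
Integrating $|\det S_0|^{-1}\exp(-ch|S_0^{-1}x|^2)$ in $x$ proves the $L^2$ bound.

\Step{2}{Complex frequencies}
Write $A_\eta=Y_0+A_\nu Y_1+Y_2A_\nu$ with $\|Y_j\|\le1$. For complex $w$ with $|w|\le c_0h$, put $M=A_\nu+wA_\eta$ and $S_w=S(M)$. If $c_0$ is small, then $\|wA_\eta\|\le1$. Thus $A_\eta=Y_0'+MY_1+Y_2M$ with $\|Y_0'\|\le3$. The Hermitian part of $\zeta M$ is bounded, so $\|e^{-2\zeta sM}\|\lesssim1$ for $0\le s\le1$. Duhamel's formula gives
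\[
\frac{dS_w}{dw}=-2\zeta\iint_{s_1,s_2\ge0,\ s_1+s_2\le1}e^{-2\zeta s_1M}(Y_0'+MY_1+Y_2M)\,e^{-2\zeta s_2M}\,ds_1\,ds_2 .
\]
The term with $MY_1$ is an exact derivative in $s_1$, and the term with $Y_2M$ is an exact derivative in $s_2$. Hence $dS_w/dw$ is bounded, and $D=S_w-S_0$ has norm $O(c_0h)$.

For small $c_0$, \eqref{eq:real} now shows that $S_w$ is invertible and that $|\det S_w|\sim|\det S_0|$. Furthermore,
\[
S_w^{-1}-S_0^{-1}=-S_0^{-1}D(1+S_0^{-1}D)^{-1}S_0^{-1}.
\]
Since $S_0$ is normal, this gives $|x^\top(S_w^{-1}-S_0^{-1})x|\lesssim c_0h|S_0^{-1}x|^2$, which \eqref{eq:real} absorbs. By \eqref{eq:S}, the function $w\mapsto p_\zeta^{\nu+w\eta}(x)$ extends holomorphically to $|w|\le c_0h$, and it is $O(h^{-d_1/2}e^{-ch|x|_\nu^2})$ there. Cauchy's estimates finish the proof.
\end{proof}

From now on, $\|K[\phi]\|_1$ denotes the norm in $L^1([1,2]\times G)$.

\begin{Prop}\label{prop:CS}
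Let $\phi\in C^N$ be supported in $\{|\nu|\le5/h\}$, with $\|\phi\|_{C^N}\lesssim1$.
\begin{enumerate}
\item[$(i)$] Suppose that $K[\phi]$ is pointwise negligible on $[1,2]\times B[\phi]$ outside a measurable set $E$. Then, up to a negligible error,
\[
\|K[\phi]\|_1\lesssim\lambda^{d/2+C\eps}\,|E|^{1/2}\,|\supp\phi|^{1/2}.
\]
\item[$(ii)$] If $\phi=1$ on $\{|\nu|\le1/h\}$, then $\|W_\lambda\|_{L^1\to L^1}\lesssim\|K[\phi]\|_1$, up to a negligible error.
\end{enumerate}
\end{Prop}

\begin{proof}
Split $\phi$ smoothly into $O(h^{-d_2})$ pieces $\phi'$, each supported within bounded distance of some $\nu\in\supp\phi$. Given $u$, choose $\eta$ with $\|\eta\|_\nu=1$ and $\eta\cdot u=\|u\|_\nu^*$. Note that $|\eta|\lesssim1/h$. Integrating by parts $N$ times in the direction $\eta$ and using Lemma \ref{lem:der}, we obtain
\begin{equation}\label{eq:decay}
|p_\zeta[\phi'](x,u)|\lesssim h^{-d_1/2}e^{-ch|x|_\nu^2}(1+h\|u\|_\nu^*)^{-N}.
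\end{equation}
In particular $\|p_\zeta[\phi]\|_{L^1}\lesssim\lambda^C$. The same bound holds for $p_\zeta$, by Hulanicki's theorem. Because of the factor $(\tau/\lambda)^N$, the range $\tau\le\lambda^{1-\eps}$ in \eqref{eq:K} is therefore negligible in $L^1(G)$, both for $K_\theta$ and for $K[\phi]$.

For $\tau\ge\lambda^{1-\eps}$ we have $h\tau\ge\lambda^{-3\eps}$. So \eqref{eq:decay} shows that $K[\phi]$ has negligible $L^1$ norm on $[1,2]\times(G\setminus B[\phi])$. Next, Plancherel's theorem in $(\theta,u)$ and Lemma \ref{lem:der} give
\[
\|K[\phi]\|_{L^2(\R\times G)}^2\lesssim\|p_\zeta[\phi]\|_{L^2}^2\int_0^\infty\Big(\frac\tau\lambda\Big)^{2N}e^{-2\tau/\lambda}\tau^{Q/2}\frac{d\tau}\tau
\lesssim\lambda^{d+C\eps}|\supp\phi| .
\]
The Cauchy--Schwarz inequality on $E$ proves $(i)$.

For $(ii)$, let $\tau\ge\lambda^{1-\eps}$. The partial Fourier transform of $(p_\zeta-p_\zeta[\phi])(\sqrt\tau x,\tau u)$ is supported in $|\mu|\ge\tau/h\ge\lambda^{2+\eps}$. By \eqref{eq:laguerre}, the operator $m(\sqrt L/\lambda)$ of Lemma \ref{lem:sub} annihilates this function. That operator is uniformly bounded on $L^1$, so $(ii)$ follows by averaging Lemma \ref{lem:sub} $(i)$ over $\theta\in[1,2]$.
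\end{proof}

The next lemma provides the gain of half a derivative. It needs no smoothness of the cutoff.

\begin{Lem}\label{lem:time}
Let $\phi$ belong to a fixed semialgebraic family of functions bounded by one. Assume that $\phi$ is supported in $\{|\nu|\le5/h\}$, and that each $b_j$ varies by at most a fixed constant $C_0$ on $\supp\phi$. Then, for every $(x,u)$, the quantity $K[\phi](\theta,x,u)$ is negligible for $\theta$ outside a set of measure $O(\lambda^{\eps-1})$. The constants are uniform in $\phi$, $x$ and $u$.
\end{Lem}

\begin{proof}
Performing the integration in $\tau$, we find $K[\phi]=c_G\,\zeta^{-d_1/2}(i\lambda)^{-N}\partial_\theta^NF(\theta)$, where
\[
F(\theta)=\int\frac{\phi(\nu)\,a_\zeta(\nu)\,d\nu}{\big(\lambda^{-1}-i\theta+\Psi_\zeta(x,\nu)-i\nu\cdot u\big)^{(Q+1)/2}} .
\]
The integral of the modulus of the integrand is $O(\lambda^C)$, since $\re\Psi_\zeta\ge0$ and $|a_\zeta|\lesssim h^{-d_1/2}$.

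An orthonormal frame that brings $J_\nu$ to block diagonal form can be chosen semialgebraically. Thus $a_\zeta$ and $\Psi_\zeta$ are semialgebraic functions of $h$, $x$, $\nu$ and the numbers $e^{-\zeta b_j(\nu)}$. Choose $\beta_j$ with $|b_j-\beta_j|\le C_0$ on $\supp\phi$, and write
\[
e^{-\zeta b_j(\nu)}=q_j\exp\big(-\zeta(b_j(\nu)-\beta_j)\big),\qquad q_j=e^{-\zeta\beta_j}.
\]
Now regard $\beta_j\in\R$ and $q_j\in\mathbb C$ as free parameters, together with $\lambda$, $h\in(0,1]$, $x$, $u$ and the parameters of the family. Set the integrand equal to zero where it is undefined or where some $|b_j(\nu)-\beta_j|>C_0$. The only exponential that remains has bounded argument. The integrand is therefore a single globally subanalytic function of $\theta$, $\nu$ and the parameters.

Lemma \ref{lem:omin} gives $|K[\phi]|\lesssim\lambda^C(\lambda\dist(\theta,\mathcal Z))^{-N}$, where $\mathcal Z$ has $O(1)$ points. This is negligible when $\dist(\theta,\mathcal Z)\ge\lambda^{\eps-1}$.
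\end{proof}

\section{Wave propagator estimates}\label{sec:upper}

\subsection{Estimates on arbitrary two-step groups}

\begin{Th}\label{thm:general}
For every homogeneous sub-Laplacian on a two-step Carnot group,
\[
\vs_1\le\frac{d-1+\omega(G)}2 .
\]
In particular, \eqref{eq:euclid} holds whenever $\omega(G)=0$.
\end{Th}

\begin{proof}
Let $\phi_0\ge0$ be a compactly supported, piecewise polynomial $C^N$ function whose translates $\phi_k=\phi_0(\cdot-k)$, $k\in\Z^{d_2}$, sum to one. A product of B-splines will do.

Lemma \ref{lem:time} applies to the $\phi_k$ with $|k|\le2/h$. Let $E$ be the subset of $[1,2]\times B[\phi_k]$ on which $|K[\phi_k]|$ exceeds the negligible bound of that lemma. Since $B[\phi_k]\subset CB_k$, Fubini's theorem gives $|E|\lesssim\lambda^{\eps-1}|B_k|$. Proposition \ref{prop:CS} then yields
\[
\|W_\lambda\|_{L^1\to L^1}\lesssim1+\lambda^{(d-1)/2+C\eps}\sum_{|k|\le2/h}|B_k|^{1/2}.
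\]
By \eqref{eq:Bvol} and the Cauchy--Schwarz inequality, the last sum is at most a constant times
\[
\lambda^{C\eps}\,I(3/h)^{1/2}\Big(\int_{|\nu|\le3/h}|U_\nu|\,d\nu\Big)^{1/2}.
\]
Lemma \ref{lem:vol} bounds this by $O(\lambda^{\omega(G)/2+C\eps})$. Let $\eps\to0$, and use \eqref{eq:interp} for the last assertion.
\end{proof}

\subsection{Estimates on groups of constant rank}
Lemma \ref{lem:time} requires only that the eigenvalues vary by $O(1)$ on each piece. On groups of constant rank we can therefore use pieces much larger than unit cubes.

\begin{Th}\label{thm:const}
If $G$ has constant rank, then
\[
\vs_1\le\frac d2-\frac12\min\Big\{1,\frac\ell\kappa\Big\}.
\]
In particular, \eqref{eq:euclid} holds whenever $\ell\ge\kappa$.
\end{Th}

\begin{proof}
Let $\psi_1$ be a semialgebraic $C^N$ function with values in $[0,1]$, equal to one for $|\nu|\le1$ and supported in $|\nu|\le2$. For dyadic $2\le T<2/h$, put $\psi_T(\nu)=\psi_1(\nu/T)-\psi_1(2\nu/T)$. By Proposition \ref{prop:CS} $(ii)$, it suffices to estimate each $\|K[\psi_T]\|_1$. As in the previous proof, the term $T=1$ is $O(\lambda^{(d-1)/2+C\eps})$. Assume that $T\ge2$.

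\Step{1}{The influence set}
For $|\nu|\sim T$, all nonzero eigenvalues of $A_\nu$ have modulus $\sim T$. By Lemma \ref{lem:alg} $(ii)$, the terms of \eqref{eq:norm} with $\alpha_i=\alpha_j=0$ vanish. Hence $\|\eta\|_\nu\lesssim|\eta|/T$, and $(x,u)\in B_\nu$ implies
\begin{equation}\label{eq:Bconst}
|x|\le\lambda^{2\eps},\qquad\dist(x,\ker J_\nu)\lesssim\lambda^{2\eps}/T,\qquad|u|\lesssim\lambda^{4\eps}/T .
\end{equation}
Since $\ker J_\nu\subset\Ab$, fact (c) gives $|B[\psi_T]|\lesssim\lambda^{C\eps}T^{-\ell-d_2}$.

\Step{2}{Counting the pieces}
For $n\in\Z^r$ let $\Omega_n=\{\nu:b(\nu)\in n+[0,1)^r\}$. Then $K[\psi_T]$ is the sum of $O(T^r)$ terms $K[\psi_T\mathbf 1_{\Omega_n}]$, and Lemma \ref{lem:time} applies to each of them.

Call $n$ \emph{active at $x$} if $|x|_\nu\le\lambda^{2\eps}$ for some $\nu\in\Omega_n\cap\supp\psi_T$. Let $\mathcal N(x)$ be the number of such $n$. The inactive terms are pointwise negligible, by \eqref{eq:K} and the case $j=0$ of Lemma \ref{lem:der}.

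If $n$ is active at $x$, then \eqref{eq:Bconst} places $(\lambda^{-2\eps}x,n/T)$ within $O(1/T)$ of a fixed bounded part of $\Sigma$. By fact (c),
\[
\int\mathcal N(x)\,dx\lesssim\lambda^{C\eps}\,T^r\,T^{-(d_1+r-\dim\Sigma)}=\lambda^{C\eps}T^{\kappa-\ell}.
\]

\Step{3}{Conclusion}
For fixed $(x,u)$, the function $K[\psi_T]$ is negligible outside a set of $\theta$ of measure $O(\lambda^{\eps-1}\mathcal N(x))$. In Proposition \ref{prop:CS} $(i)$ we may therefore take
\[
|E|\lesssim\lambda^{C\eps}T^{-\ell-d_2}\min\{1,T^\kappa/\lambda\}.
\]
Since $|\supp\psi_T|\lesssim T^{d_2}$, we obtain
\[
\|K[\psi_T]\|_1^2\lesssim1+\lambda^{d+C\eps}\,T^{-\ell}\min\{1,T^\kappa/\lambda\}\lesssim\lambda^{d-\min\{1,\ell/\kappa\}+C\eps}.
\]
There are $O(\log\lambda)$ values of $T$, and the theorem follows.
\end{proof}

\section{Failure of the Euclidean estimate}\label{sec:lower}

Throughout this section no $\ad_x$ is onto, that is, $\Ab=\R^{d_1}$. We write $n_0\ge1$ for the dimension of $Z_x$ at regular points. Since $[x,x]=0$, the hypothesis always holds when $d_2\ge d_1$.

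\subsection{The exact loss on groups of constant rank}

\begin{Th}\label{thm:counter}
Suppose that $G$ has constant rank and that no $\ad_x$ is onto. Then
\[
\vs_p=d\,\Big|\frac1p-\frac12\Big|,\qquad1\le p\le\infty .
\]
\end{Th}

\begin{proof}
The upper bound follows from Theorem \ref{thm:const} and \eqref{eq:interp}. For the lower bound we may assume that $p\le2$.

Let $2r$ be the rank, and let $n_1=d_1-2r$ be the dimension of $\ker J_\mu$. By Lemma \ref{lem:alg}, $\dim R_x=2r$ at regular points. Hence $n_0=d_2-2r$, and
\begin{equation}\label{eq:count}
n_0-n_1=d_2-d_1 .
\end{equation}

\Step{1}{Choice of the cutoffs}
The function $\Lambda=\frac12\operatorname{tr}|A_\mu|$ is a norm. Because the rank is constant, $\Lambda$, $|A_\mu|$, $b_1\cdots b_r$ and $\ker J_\mu$ depend smoothly on $\mu\ne0$, and $b_r\gtrsim\Lambda$.

Let $\delta>0$ be small, and let $y_0$ be a regular point with $|y_0|^2=\delta$. Let $\mu_0$ be a point of $Z_{y_0}\cap\{\Lambda=1-\delta\}$ at maximal distance from the origin. At $\mu_0$, the Hessian of $\Lambda|_{Z_{y_0}}$ is positive definite on $\ker d\Lambda$, and it annihilates the radial direction. The Hessian of $\sqrt\Lambda$ on $Z_{y_0}$ is
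\[
\tfrac12\Lambda^{-1/2}\nabla^2\Lambda-\tfrac14\Lambda^{-3/2}\,d\Lambda\otimes d\Lambda ,
\]
so it is nondegenerate at $\mu_0$. By continuity, it is uniformly nondegenerate on $Z_y$ near $\mu_0$, for $y$ near $y_0$.

Take $\chi$ with $\chi(1)=1$ and support in $\{\sigma^2<1+\delta\}$. Take a smooth $\psi$ supported in a small ball about $\mu_0$ and equal to one near $\mu_0$. For small $\delta$ we have $\Lambda+2b_r>1+\delta$ on $\supp\psi$.

Let $V_0$ be the kernel of $\chi(\sqrt L)e^{i\lambda\sqrt L}$, an operator with the same norms as $W_\lambda$. Define $V$ by $V^\mu=\psi(\mu)V_0^\mu$. The kernel $V_0$ is the image under that operator of the fixed Schwartz function $\mathcal K_{\chi_1(\sqrt L)}$, where $\chi_1\in C_c^\infty((0,\infty))$ and $\chi_1\chi=\chi$. Thus
\begin{equation}\label{eq:Vp}
\|V\|_{L^p}\lesssim\|V_0\|_{L^p}\lesssim\|W_\lambda\|_{L^p\to L^p}.
\end{equation}
Only the term $n=0$ of \eqref{eq:laguerre} contributes to $V$, so
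\[
V^\mu(x)=\psi(\mu)\,c_0(x,\mu)\int_{\ker J_\mu}\chi\big(\sqrt{|\xi|^2+\Lambda(\mu)}\big)\,e^{i\lambda\sqrt{|\xi|^2+\Lambda(\mu)}+i\xi\cdot x}\,d\xi .
\]
For $|x|\le\lambda$, the $\mu$-derivatives of order $j$ of this expression are $O(\lambda^j)$. To see this, use a smooth frame of $\ker J_\mu$, and write the Gaussian in $c_0$ as a Schwartz function of $|A_\mu|^{1/2}x$. Therefore
\begin{equation}\label{eq:Vdecay}
|V(x,u)|\lesssim_j(1+|u|/\lambda)^{-j},\qquad|x|\le\lambda .
\end{equation}

\Step{2}{Restriction to $Z_y$}
Let $x=\lambda y$ with $y$ near $y_0$, and let $\mu\in Z_y$. Then $y\in\ker J_\mu$, and the Gaussian equals one. The phase $\sqrt{|\xi|^2+\Lambda}+\xi\cdot y$ has a unique critical point, which is nondegenerate and satisfies $|\xi|^2+\Lambda=\Lambda/(1-|y|^2)$. Stationary phase gives
\[
V^\mu(\lambda y)=\lambda^{-n_1/2}\,q(\lambda,y,\mu)\,e^{i\lambda\sqrt{(1-|y|^2)\Lambda(\mu)}},\qquad\mu\in Z_y .
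\]
The amplitude $q$ is supported in $\supp\psi$ and has bounded derivatives in $\mu$. For large $\lambda$ it is bounded away from zero near $(y_0,\mu_0)$.

This function of $\mu\in Z_y$ is the Fourier transform of
\[
f(v)=\int_{Z_y^\perp}V(\lambda y,v+u')\,du',\qquad v\in Z_y .
\]
By Plancherel's theorem, $\|f\|_2^2\gtrsim\lambda^{-n_1}$. By Step 1 and a second use of stationary phase, $\|f\|_\infty\lesssim\lambda^{-(n_1+n_0)/2}$. With \eqref{eq:count} we obtain
\[
\int|V(\lambda y,u)|\,du\ge\|f\|_1\ge\frac{\|f\|_2^2}{\|f\|_\infty}\gtrsim\lambda^{(d_2-d_1)/2}.
\]

\Step{3}{Conclusion}
The points $\lambda y$ fill a set of measure $\sim\lambda^{d_1}$. For any $\eps>0$, Step 2, \eqref{eq:Vdecay} and H\"older's inequality give
\[
\lambda^{d/2}\lesssim\int_{|x|\le\lambda,\ |u|\le\lambda^{1+\eps}}|V|\lesssim\lambda^{(d+d_2\eps)(1-1/p)}\|V\|_{L^p}.
\]
By \eqref{eq:Vp}, this proves that $\vs_p\ge d(1/p-1/2)$.
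\end{proof}

\subsection{A necessary condition on arbitrary two-step groups}
We now drop the assumption of constant rank. Fix a regular point $x$. Implicit constants may depend on $x$, but exponents do not. The limits of $a_z$ and $-i\Psi_z$ as $z\to-i$ are
\[
a(\nu)=\prod_j\frac{b_j(\nu)}{\sin b_j(\nu)},\qquad\Phi(\nu)=\tfrac14\langle A_\nu\cot(A_\nu)x,x\rangle .
\]
Suppose that $|\nu|\lesssim T$, with $T\ge1$, and that the spectrum of $A_\nu$ has distance $\gtrsim1$ from $\pi\Z\setminus\{0\}$. The resolvent formula for $A_\nu\cot A_\nu$ then shows that $\Phi$ is holomorphic and $O(T)$ on a complex ball of radius $\sim1$ about $\nu$.

\begin{Lem}\label{lem:jac}
For every large $T$ there is a measurable set $\Omega\subset\{|\nu|\le3T\}$ such that
\[
\int_\Omega|a|\,|\det\nabla^2\Phi|^{1/2}\,d\nu\gtrsim T^{1/4}.
\]
For $\nu\in\Omega$, the spectrum of $A_\nu$ has distance $\gtrsim1$ from $\pi\Z\setminus\{0\}$, and one has $|J_\nu x|\le1$ and $|\det\nabla^2\Phi(\nu)|\ge T^{-C}$.
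\end{Lem}

\begin{proof}
Choose an open cone in $Z_x$ on which the distinct positive eigenvalues $\beta_j(\mu)$ of $A_\mu$ have constant multiplicities $m_j$. Let $P_j(\mu)$ be the real projection onto the eigenspace of $A_\mu^2$ with eigenvalue $\beta_j^2$. After shrinking the cone, $\beta_j$ and $P_j$ are smooth up to its boundary away from the origin, and $\beta_j\sim|\mu|$. They are homogeneous of degrees one and zero. Put $r=\sum m_j$.

\Step{1}{Avoiding the poles}
We claim that, for some $c_1>0$, the cone contains a set $\Omega_0$ of $n_0$-dimensional measure $\gtrsim T^{n_0}$ on which
\[
cT\le|\mu|\le2T,\qquad\beta_j(\mu)\in[c_1,\pi/4]+\pi\Z\quad\text{for all }j .
\]
Choose $\sigma_0$ and $c_1$ with $2c_1\le\sigma_0\beta_j(e)\le\pi/8$ for all unit vectors $e$ in the cone. By the pigeonhole principle on the torus, the $\sigma\in[0,T]$ with $\dist(\sigma\beta_j(e),\pi\Z)\le c_1$ for all $j$ form a set of measure at least $2cT$, uniformly in $e$. The points $(\sigma+\sigma_0)e$, for such $\sigma\ge cT$, prove the claim.

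\Step{2}{The quadratic part of the phase}
Write $\nu=\mu+\nu'$ with $\mu\in Z_x$ and $\nu'\perp Z_x$. We use $\mu$ and $w=J_\nu x\in R_x$ as linear coordinates. With $g(\alpha)=(\alpha\cot\alpha-1)/\alpha^2$, we have
\[
4\Phi=|x|^2+\langle g(A_\nu)w,w\rangle=|x|^2+\langle g(A_\mu)w,w\rangle+O(|w|^3).
\]
By Lemma \ref{lem:alg} $(i)$, $R_x$ contains $\ran J_\mu$. So $g(A_\mu)$ restricts to a symmetric map $M(\mu)$ of $R_x$. For $\mu\in\Omega_0$ its eigenvalues are $g(\beta_j)\sim1/T$ and possibly $g(0)=-1/3$. Hence $|\det M|\sim T^{-2r}$.

Let $D_0(\mu,w)$ be the Hessian determinant of $\langle M(\mu)w,w\rangle$ in $(\mu,w)$. It is a homogeneous polynomial of degree $2n_0$ in $w$. Taking the Schur complement gives
\[
|D_0(\mu,w)|=|\det2M|\,|\det\mathcal Q|,\qquad
\mathcal Q=\nabla_\mu^2\langle M(\mu)^{-1}v,v\rangle\big|_{v=M(\mu)w}.
\]
Put $\gamma=3+1/g$. Then $\langle M^{-1}v,v\rangle=-3|v|^2+\sum\gamma(\beta_j)|P_jv|^2$. At $\beta=\beta_j(\mu)$, $\mu\in\Omega_0$, the function $\gamma$ and its first two derivatives differ by $O(1)$ from those of $\beta\tan\beta$. Thus $\gamma$, $\gamma'$ and $\gamma''$ are positive and $\sim T$ there.

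Given $\mu\in\Omega_0$, choose $v\in\ran J_\mu$ with $|P_jv|^2=m_j\beta_j/\gamma'(\beta_j)\sim1$. For $\xi\in Z_x$ let $\dot\beta_j=\xi\cdot\nabla\beta_j$. By homogeneity,
\[
\mathcal Q(\xi,\xi)=\sum_j\gamma''(\beta_j)|P_jv|^2\dot\beta_j^2+\sum_jm_j\beta_j\nabla^2\beta_j(\xi,\xi)+O\big(|\dot\beta||\xi|+|\xi|^2/T\big).
\]
Differentiating $\sum m_j\beta_j^2=|\mu|^2$ twice shows that the second sum equals $|\xi|^2-\sum m_j\dot\beta_j^2$. For large $T$ we get
\[
\mathcal Q(\xi,\xi)\gtrsim|\xi|^2+T|\dot\beta|^2 .
\]
Since $|\dot\beta|\sim|\xi|$ in the radial direction, $\det\mathcal Q\gtrsim T$. As $|M^{-1}v|\sim T$, we conclude that
\begin{equation}\label{eq:D0}
\sup_{|w|\le1}|D_0(\mu,w)|\gtrsim T^{1-2r-2n_0},\qquad\mu\in\Omega_0 .
\end{equation}

\Step{3}{The full phase}
Fix $\mu\in\Omega_0$, and let $D(w)$ be the Hessian determinant of $4\Phi$ in $(\mu,w)$. It is holomorphic and $O(T^{d_2})$ on a fixed ball. The $\mu\mu$, $\mu w$ and $ww$ blocks of the Hessian vanish at $w=0$ to orders at least two, one and zero. Hence $D_0$ is the homogeneous part of degree $2n_0$ of $D$.

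Let $\eps_1=1/(4d_2)$. On the ball $|w|\le T^{-\eps_1}$, a Taylor polynomial of $D$, of degree depending only on $d$, approximates $D$ to within $O(T^{-10d})$. All norms on polynomials of bounded degree are equivalent. Therefore \eqref{eq:D0} implies that
\[
|D(w)|\gtrsim T^{1-2r-2n_0-2n_0\eps_1}
\]
on a fixed proportion of this ball. Let $\Omega$ be the set of all such $(\mu,w)$.

The pointwise assertions are then clear, and $|a|\gtrsim T^r$ on $\Omega$. The integral is at least a constant times
\[
T^{n_0-(d_2-n_0)\eps_1}\cdot T^r\cdot T^{1/2-r-n_0-n_0\eps_1}=T^{1/4}.\qedhere
\]
\end{proof}

\begin{Th}\label{thm:nec}
Let $G$ be any two-step Carnot group on which no $\ad_x$ is onto. Then $\vs_1>(d-1)/2$ for every homogeneous sub-Laplacian on $G$.
\end{Th}

\begin{proof}
In \eqref{eq:K} take $N=0$ and $h=\lambda^{-2}$. Put $T=\lambda^\delta$ and $\eps=\delta/(8d_2)$, where $\delta>0$ is small and depends only on the dimensions. Fix a regular $x$, and let $\Omega$ be given by Lemma \ref{lem:jac}.

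The function $k(\theta,u)=K_\theta(x,u)$ is $O(\lambda^C)$. For $\tau>0$, its Fourier transform $\widehat k(\tau,\mu)$ is a constant multiple of $\tau^{-1/2}e^{-\tau/\lambda}p^\mu_{\zeta/\tau}(x)$. If $\tau\sim\lambda$ and $\nu=\mu/\tau$ is close to $\Omega$, then \eqref{eq:mehler} gives
\begin{equation}\label{eq:khat}
\widehat k(\tau,\mu)=c_G\,\tau^{(d_1-1)/2}e^{-\tau/\lambda}\,a(\nu)\,e^{-i\tau\Phi(\nu)}\big(1+O(T^C/\lambda)\big),\qquad c_G\ne0 .
\end{equation}

\Step{1}{A lower bound on each plate}
For $\nu\in\Omega$, let $H_\nu=|\nabla^2\Phi(\nu)|$ be the absolute value of the Hessian matrix. Its eigenvalues lie in $[T^{-C},T^C]$. Let $\Pi_\nu$ be the plate of those $(\theta,u)$ for which
\[
|\theta+\nu\cdot u-\Phi(\nu)|\le\lambda^{\eps-1},\qquad|H_\nu^{-1/2}(u-\nabla\Phi(\nu))|\le\lambda^{\eps-1/2}.
\]
We claim that
\begin{equation}\label{eq:plate}
\int_{\Pi_\nu}|k|\gtrsim\lambda^{(d_1-1)/2}|a(\nu)| .
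\end{equation}
Put $\tau=\lambda s$ and $\mu=\tau\nu+\lambda^{1/2}H_\nu^{-1/2}\eta$, with $1\le s\le2$ and $|\eta|\le1/2$. By Taylor's formula, $\tau\Phi(\mu/\tau)$ differs by at most $1/4$ from the linear function
\[
l(\tau,\mu)=\tau\Phi(\nu)+\nabla\Phi(\nu)\cdot(\mu-\tau\nu).
\]
Also $a(\mu/\tau)=a(\nu)(1+o(1))$. Let $\psi(s,\eta)\ge0$ be a fixed nonzero bump function supported in this region. By \eqref{eq:khat},
\[
\Big|\iint\widehat k\,e^{il}\,\psi\,ds\,d\eta\Big|\gtrsim\lambda^{(d_1-1)/2}|a(\nu)| .
\]
By Parseval's formula, the integral on the left equals
\[
\iint k(\theta,u)\,\widehat\psi\Big(\lambda\big(\theta+\nu\cdot u-\Phi(\nu)\big),\ \lambda^{1/2}H_\nu^{-1/2}\big(u-\nabla\Phi(\nu)\big)\Big)\,d\theta\,du .
\]
The part outside $\Pi_\nu$ decays faster than any power of $\lambda$, and $|a|\ge1$. This proves \eqref{eq:plate}.

The plate $\Pi_\nu$ has diameter at most $\lambda^{-1/3}$, and its centre is
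\[
\Gamma(\nu)=\big(\Phi(\nu)-\nu\cdot\nabla\Phi(\nu),\ \nabla\Phi(\nu)\big).
\]
The first coordinate equals $\frac14\langle(A_\nu/\sin A_\nu)^2x,x\rangle$, which is $\sim1$ on $\Omega$. So all the plates lie in $\Theta\times\R^{d_2}$, for a compact interval $\Theta=\Theta(x)\subset(0,\infty)$.

\Step{2}{Distant plates rarely meet}
Let $\varrho=T^{-C_1}$, with $C_1$ large. On each ball of radius $20\varrho$ centred at a point $\nu\in\Omega$, the Hessian of $\Phi$ then varies by much less than the smallest eigenvalue of $H_\nu$. In particular $\nabla\Phi$ is a diffeomorphism on such a ball.

Call $\nu\in\Omega$ \emph{bad} if there is $\nu'\in\Omega$ with $|\nu-\nu'|>10\varrho$ and $|\Gamma(\nu)-\Gamma(\nu')|<3\lambda^{-1/3}$. We show that the bad set has measure $O(T^C\lambda^{-1/3})$.

Cover $\Omega$ by $O(T^C)$ balls $\mathcal B_i$ of radius $\varrho$ centred in $\Omega$. The set $\Gamma(3\mathcal B_i)$ is a graph $\theta=\theta_i(u)$, with $\nabla\theta_i(\nabla\Phi(\nu))=-\nu$ and $|\nabla^2\theta_i|\le T^C$. Suppose that $\nu\in\mathcal B_i$ is bad, with $\nu'\in\mathcal B_j$. Then $3\mathcal B_i$ and $3\mathcal B_j$ are $2\varrho$-separated, so $|\nabla(\theta_i-\theta_j)|\ge2\varrho$ on the common domain of $\theta_i$ and $\theta_j$.

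The point $u=\nabla\Phi(\nu)$ lies in that domain, at distance at least $T^{-C}$ from its boundary, and $|\theta_i(u)-\theta_j(u)|\le T^C\lambda^{-1/3}$. On a ball of radius $T^{-C}$ about such a point, some fixed directional derivative of $\theta_i-\theta_j$ is at least $\varrho$. These points $u$ therefore form a set of measure $O(T^C\lambda^{-1/3})$. Pulling back by $\nabla\Phi$ and summing over $i$ and $j$ gives the bound.

Let $\Omega'$ be the set of points of $\Omega$ that are not bad. For small $\delta$, the integral estimate of Lemma \ref{lem:jac} still holds on $\Omega'$.

\Step{3}{Conclusion}
Suppose that $\nu,\nu'\in\Omega'$ and that $\Pi_\nu$ meets $\Pi_{\nu'}$. Then $|\nu-\nu'|\le10\varrho$. Hence $H_{\nu'}\sim H_\nu$, and
\[
|H_\nu^{1/2}(\nu-\nu')|\lesssim\big|H_\nu^{-1/2}\big(\nabla\Phi(\nu)-\nabla\Phi(\nu')\big)\big|\lesssim\lambda^{\eps-1/2}.
\]
It follows that, for every $(\theta,u)$,
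\[
\int_{\Omega'}\mathbf 1_{\Pi_\nu}(\theta,u)\,(\det H_\nu)^{1/2}\,d\nu\lesssim\lambda^{d_2(\eps-1/2)} .
\]
Integrating \eqref{eq:plate} over $\Omega'$ against $(\det H_\nu)^{1/2}d\nu$ now gives
\[
\int_\Theta\int|K_\theta(x,u)|\,du\,d\theta\gtrsim\lambda^{(d-1)/2-d_2\eps}\,T^{1/4}=\lambda^{(d-1)/2+\delta/8}
\]
for all large $\lambda$. For some integer $n$, the interval $\Theta=[1/n,n]$ works for a set of $x$ of positive measure. Fatou's lemma and Lemma \ref{lem:sub} $(ii)$ yield $\vs_1\ge(d-1)/2+\delta/8$.
\end{proof}

\section{Estimates for particular classes of groups}\label{sec:appl}

We begin with classes of groups on which the multiplier problem has been studied.

\begin{Th}\label{thm:classes}
The following hold for every homogeneous sub-Laplacian.
\begin{enumerate}
\item[$(i)$] Formula \eqref{eq:euclid} holds if $d_2\le\rank J_\mu$ for all $\mu\ne0$. It also holds on direct products of such groups with each other and with $\R^n$. This includes all groups with $d_2\le2$ and all products of M\'etivier groups.
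\item[$(ii)$] Formula \eqref{eq:euclid} holds on all Heisenberg--Reiter groups.
\item[$(iii)$] On $N_{3,2}\times\R^n$, $n\ge0$, one has $\vs_p=d|1/p-1/2|$ for all $p$.
\end{enumerate}
Consequently, among two-step groups, the conjecture \eqref{eq:conj} is true for $d\le5$ and false in every dimension $d\ge6$.
\end{Th}

\begin{proof}
$(i)$ By compactness of the unit sphere, $\det(1+J_\nu)\gtrsim(1+|\nu|)^{d_2}$. Hence $I(R)\lesssim\log R$ and $\omega(G)=0$. The exponent $\omega$ is subadditive under direct products and is not affected by abelian factors. So Theorem \ref{thm:general} applies. A nonzero skew-symmetric matrix has rank at least two. On a M\'etivier group, $\rank J_\mu=d_1>d_2$.

$(ii)$ The first layer of a Heisenberg--Reiter group is $\R^{d_2\times n}\times\R^n$, and its bracket is $[(x,y),(x',y')]=xy'-x'y$. For $\mu\ne0$ one has $\ker J_\mu=\{(x,0):\mu^\top x=0\}$. So the group has constant rank $2n$, and $\ell\ge n\ge\kappa$. Theorem \ref{thm:const} applies.

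$(iii)$ The bracket of $N_{3,2}$ is the cross product of $\R^3$. On $N_{3,2}\times\R^n$ we therefore have $\rank J_\mu=2$ for $\mu\ne0$, and $\rank\ad_x\le2<3=d_2$ for all $x$. Theorem \ref{thm:counter} applies.

Finally, every two-step group with $d\le6$ other than $N_{3,2}$ has $d_2\le2$. On the groups in $(iii)$, the matrix $J_\mu^2$ has constant rank and a single nonzero eigenvalue. By \cite{Ma} (by \cite{MM13} when $n=0$) and \cite{MM16}, these groups have $\vs_{\rm mult}=d/2$, whereas $\vs_1=d/2$.
\end{proof}

A bracket with given $d_1$ and $d_2$ is a $d_2$-tuple of linearly independent skew-symmetric matrices. In the next statement, ``almost every'' refers to Lebesgue measure on such tuples.

\begin{Th}\label{thm:generic}
Let $1\le d_2\le\binom{d_1}2$. If $d_2<d_1$, then \eqref{eq:euclid} holds for almost every bracket and every homogeneous sub-Laplacian. If $d_2\ge d_1$, then $\vs_1>(d-1)/2$ for every bracket and every homogeneous sub-Laplacian.
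\end{Th}

\begin{proof}
The second assertion is contained in Theorem \ref{thm:nec}.

For the first, let the entries above the diagonal be independent standard Gaussian variables. The choice of norm on $\R^{d_2}$ does not affect $\omega$, so we use the standard one. Then $J_\nu x$ is a Gaussian vector in $x^\perp$, with covariance $|\nu|^2|x|^2$ times the identity. The volume of $\{x:|x|_\nu\le1\}$ is a constant multiple of $\det(1+J_\nu)^{-1}$. Therefore
\[
\mathbb E\,\det(1+J_\nu)^{-1}\lesssim\int_{|x|\le1}\mathbb P(|J_\nu x|\le1)\,dx\lesssim\min\{1,|\nu|^{1-d_1}\}.
\]
Since $d_2\le d_1-1$, we get $\mathbb E\,I(2^j)\lesssim j$ for $j\ge1$. Thus $\sum_jj^{-3}I(2^j)$ is finite almost surely, and $\omega(G)=0$ almost surely. Theorem \ref{thm:general} completes the proof.
\end{proof}

\begin{Rem}
We do not characterise \eqref{eq:euclid} among all two-step groups. Our results leave undecided certain groups with $\omega(G)>0$ on which some $\ad_x$ is onto. In constant rank the only undecided case is $0<\ell<\kappa$, of which we know no example. We also make no claim about boundedness at the endpoint $s=\vs_p$.
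\end{Rem}

\end{document}
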